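\documentclass{amsproc}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{claim}{Claim}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\ep}{\varepsilon}
\newcommand{\nt}{\nabla_\theta}
\newcommand{\loc}{\mathrm{loc}}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[Isolated singularities beyond the analytic case]{Isolated singularities of elliptic Monge-Amp\`ere equations beyond the analytic case}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass{35J96, 35B60, 53C42}
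\keywords{Monge-Amp\`ere equation, isolated singularity, unique continuation, prescribed curvature.}

\begin{abstract}
We study convex solutions of $\det D^2z=\varphi(x,z,Dz)>0$ with a non-removable isolated singularity, in any dimension $n\geq2$, when $\varphi$ is only locally Lipschitz. We prove that any open piece of the limit gradient at the singularity determines the solution, and that the limit gradients form a dense set of ovaloids. Uniqueness fails for H\"older continuous $\varphi$, whatever the exponent. If $\varphi$ is analytic except for a Lipschitz dependence on $|x|$, the limit gradients are exactly the analytic ovaloids.
\end{abstract}

\maketitle

\section{Introduction}

The local theory of isolated singularities of the Monge-Amp\`ere equation
\begin{equation}\label{ma}
\det D^2z=\varphi(x,z,Dz)>0
\end{equation}
goes back to J\"orgens \cite{Jor}, who treated $\varphi=1$ in the plane. For $n=2$ and real analytic $\varphi$, G\'alvez, Jim\'enez and Mira \cite{GJM} classified these singularities. The gradient of a singular convex solution accumulates on an analytic, strictly convex curve, this curve determines the solution, and every such curve occurs. The last two assertions rest on the Cauchy-Kowalevsky theorem. For $\varphi$ of class $C^k$, the results of \cite{GJM} describe the asymptotic behavior, but give neither uniqueness nor existence.

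Here we remove the analyticity assumption, in all dimensions, and we find the exact point of the H\"older scale at which the limit of the gradient starts to determine the solution.

Let $n\geq2$, let $\varphi>0$ be defined on an open set $\cU\subset\R^{2n+1}$, and put $\cH=\{p\in\R^n:(0,0,p)\in\cU\}$. By a \emph{solution} we mean a $C^2$ solution of \eqref{ma} with $D^2z>0$. A solution on a punctured ball about the origin extends to a convex function on the ball, namely the supremum of its tangent affine functions. We always assume that $z(0)=0$. The origin is an \emph{isolated singularity} if the extension is not $C^2$. The \emph{limit gradient} $\gamma(z)\subset\R^n$ is the set of limit points of $Dz(x)$ as $x\to0$.

We denote by $\cM_1$ the set of germs of solutions with an isolated singularity at the origin and $\gamma(z)\subset\cH$. An \emph{ovaloid} is a compact convex $C^2$ hypersurface of $\R^n$ with positive principal curvatures. We denote by $\cM_2$ the set of ovaloids contained in $\cH$, with the topology of $C^2$ convergence of support functions. Finally, $\varphi$ is \emph{partially analytic} if
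$$\varphi(x,z,p)=\hat\varphi(|x|,x,z,p),$$
where $\hat\varphi$ is locally Lipschitz on $[0,\infty)\times\mathcal V$ for some open set $\mathcal V\subset\mathbb C^{2n+1}$ containing $\cU$, and holomorphic in its last $2n+1$ variables.

Our main result is the following.

\begin{theorem}\label{main}
Let $n\geq 2$ and let $\varphi>0$ be locally Lipschitz in $\cU$. Then $z\mapsto\gamma(z)$ maps $\cM_1$ into $\cM_2$, and:
\begin{enumerate}
\item This map is injective. In fact, if $\gamma(z_1)$ and $\gamma(z_2)$ have a non-empty open piece in common, then $z_1=z_2$ near the origin.
\item Its image is dense in $\cM_2$.
\item If $\varphi$ is partially analytic, it is a bijection from $\cM_1$ onto the set of analytic ovaloids in $\cH$.
\end{enumerate}
On the other hand, for every $n\geq2$ and $\alpha\in(0,1)$ there is a positive $\varphi\in C^{0,\alpha}_{\loc}(\R^{2n+1})$ for which two different germs have the unit sphere as limit gradient.
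\end{theorem}

For even $n$, the change $z(x)\mapsto-z(-x)$ preserves the limit gradient and turns concave solutions into convex solutions for $\varphi(-x,-z,p)$. This accounts for the factor $\mathbb Z_2$ in \cite[Theorem 1]{GJM}, which is thus the case of item (3) where $n=2$ and $\varphi$ is analytic. For odd $n$ there are no concave solutions.

For a general Lipschitz $\varphi$ we do not give an intrinsic description of the image. It depends on $\varphi$, and by item (1) it obeys an identity principle, so it cannot consist of all the ovaloids of some class $C^k$, $k\leq\infty$. See Remark \ref{examples}.

We derive Theorem \ref{main} from three results. Theorem \ref{asym} gives the asymptotic behavior and the regularity of the limit gradient. Theorem \ref{uniq}, which is the core of the paper, gives uniqueness. Theorem \ref{exist} gives existence.

The Legendre transform relates isolated singularities to an obstacle problem, for which the limit gradient is the free boundary. Savin \cite{Sav} began the regularity theory of this problem. Huang, Tang and Wang \cite{HTW} proved in all dimensions that the free boundary is smooth or analytic when $\varphi=\varphi(Dz)$ is so. Jin, Tu and Xiong \cite{JTX} proved $C^{2,\beta}$ regularity for H\"older data, together with a Liouville theorem. We start from \cite{JTX}, and the fact that $\gamma(z)\in\cM_2$ is essentially contained there. The polar variables of Section 2 are those of \cite{HTW}. See also \cite{JX} for the Dirichlet problem with a point mass. For a right-hand side $\varphi=\varphi(x)$, unique continuation from an \emph{open subset of the domain} was proved by Mooney \cite{Moo} when $\varphi\in C^{1,\alpha}$, and recently by Lu \cite{Lu} when $\varphi\in C^{0,1/2}$. In our problem the data are given on part of the blown-up singular point, where ellipticity degenerates.

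Let us describe the proof of uniqueness. Near the singularity the metric $D^2z$ is conformal to an asymptotically hyperbolic one, and we use a Carleman estimate in the spirit of Mazzeo \cite{Maz}. For Lipschitz $\varphi$, however, the linearized equation need not have Lipschitz coefficients, as the classical estimates require (see \cite{Tar} for non-Lipschitz coefficients in the uniformly elliptic case). We handle this in two steps. First, the curvature of a Hessian metric is quadratic in the third derivatives \cite{Cal}, and this lets us build weights with bounded Hessian, as in the theory of harmonic coordinates \cite{DK}. Second, we linearize at one solution only, and remove the quadratic error by an iteration on the Carleman parameter.

An Appendix applies Theorem \ref{main} to convex hypersurfaces of prescribed curvature.

\section{Asymptotic behavior at the singularity}

The following conventions will be in force.
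\begin{itemize}
\item $\varphi>0$ is locally Lipschitz, and $z\in\cM_1$ is defined for $|x|\leq\rho$. We reduce $\rho$ whenever necessary.
\item $f(x)=\varphi(x,z,Dz)$. Since $\gamma(z)\subset\cH$, the point $(x,z,Dz)$ stays in a compact subset of $\cU$. So $f$ lies between two positive constants.
\item $x=r\theta$ with $\theta\in\Sp:=\Sp^{n-1}$, and $\nt$ is the covariant derivative of $\Sp$. Block matrices refer to the splitting $\R^n=\theta^\perp\oplus\R\theta$.
\item $s=\frac2nr^{n/2}$, \ $b=1+\frac2n$, \ $N_\ep=\Sp\times[0,\ep]$.
\item If $h$ is the support function of an ovaloid in $\cH$, then $Dh(\theta)=\nt h+h\theta$ is its point with outer normal $\theta$. We put
\begin{equation}\label{M0}
A=\nt^2h+hI>0,\qquad m=\frac{\varphi(0,0,Dh)}{\det A},\qquad M_0=\begin{pmatrix}A&0\\0&m\end{pmatrix}.
\end{equation}
\end{itemize}

Write $z(r\theta)=r\zeta(\theta,s)$. A computation gives $D^2z=S\,M[\zeta]\,S$, where $S={\rm diag}(r^{-1/2}I,r^{(n-1)/2})$ has determinant one and
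$$M[\zeta]=\begin{pmatrix}\nt^2\zeta+(\zeta+\frac n2s\zeta_s)I&\nt\zeta_s\\ (\nt\zeta_s)^T&\zeta_{ss}+b\,\zeta_s/s\end{pmatrix}.$$
Thus \eqref{ma} becomes
\begin{equation}\label{polar}
\det M[\zeta]=\varphi(J[\zeta]),\qquad J[\zeta]=\big(r\theta,\ r\zeta,\ \nt\zeta+(\zeta+\tfrac n2s\zeta_s)\theta\big).
\end{equation}

\begin{theorem}\label{asym}
Under these conventions, there is $\alpha\in(0,1)$ such that:
\begin{enumerate}
\item $\gamma(z)$ is an ovaloid of class $C^{2,\alpha}$. Let $h$ be its support function.
\item For small $\ep$ we have $\zeta\in C^{2,\alpha}(N_\ep)$, with $\zeta=h$, $\zeta_s=0$ and $M[\zeta]=M_0$ at $s=0$. In particular,
$$z(r\theta)=rh(\theta)+\frac{m(\theta)}{n(n+1)}\,r^{n+1}+O(r^{n+1+\alpha}).$$
\item If $\varphi\in C^{k,1}_{\loc}$, then $\gamma(z)$ is $C^{k+2,\alpha}$. If $\varphi$ is partially analytic, then $\gamma(z)$ is analytic.
\end{enumerate}
\end{theorem}

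We shall use the following known facts about convex Alexandrov solutions $v\geq0$ of $\det D^2v=g\chi_{\{v>0\}}$. In (A) and (B) the domain is bounded and convex, $v$ is a positive constant on its boundary, $g$ lies between two positive constants, and $K=\{v=0\}$ has interior points.
\begin{enumerate}
\item[(A)] $K$ is strictly convex and $Dv$ is H\"older continuous near $K$ (\cite{Sav}, \cite[Proposition 2.18 and Theorem 1.4]{JTX}).
\item[(B)] If $g$ is H\"older continuous, then $\partial K$ is an ovaloid of class $C^{2,\beta}$ for some $\beta\in(0,1)$, and $v$ is comparable to $\dist(\cdot,K)^{(n+1)/n}$ near $K$ (\cite[Theorem 1.5]{JTX}).
\item[(C)] If $g=1$, the domain is $\R^n$, $v\not\equiv0$ and $K$ is unbounded, then $v=(\frac12|x'|^2-x_n)_+^{(n+1)/n}$ up to an affine change of variables and a positive factor (\cite[Theorem 1.1]{JTX}).
\end{enumerate}

We also need three lemmas on the singular operator in \eqref{polar}. Linear estimates of this kind are known, see \cite{HTW} and its references. We prove the versions we need.

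\begin{lemma}\label{liou}
Let $L_0w:=\Delta_\xi w+w_{ss}+bw_s/s=0$ in $\{(\xi,s)\in\R^{n-1}\times\R:s>0\}$, with $|w|\leq C(1+|\xi|+s)^\ell$. Then $w$ is a polynomial in $\xi$ and $s^2$.
\end{lemma}

\begin{proof}
The function $s^{1-b}$ is a solution that tends to $+\infty$ as $s\to0$. Adding small multiples of it, we see that the maximum principle holds for bounded functions with no condition on $\{s=0\}$.

Write $\xi=(\xi_1,\xi'')$. Suppose $|w|\leq1$ for $|\xi_1|,|\xi''|,s\leq1$, and let $0<s_0\leq1/2$. For $\xi_1>0$, compare the part of $w$ that is odd in $\xi_1$ with
$$\pm\big(|\xi''|^2+2(s^2-s_0^2)^2+C\xi_1(2-\xi_1)\big),$$
where $C=C(n)$ is large. This gives $|w_{\xi_1}(0,s_0)|\leq2C$. By translation, scaling and iteration, all $\xi$-derivatives of $w$ of order greater than $\ell$ vanish. So $w$ is a polynomial in $\xi$, with coefficients $c(s)$ bounded near $s=0$. By descending induction on the degree, each $c''+bc'/s$ is a polynomial in $s^2$, and hence so is $c$.
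\end{proof}

Given $\alpha\in(0,1)$, let $\cY_\ep$ be $C^\alpha(N_\ep)$ with the norm $\|u\|_\ep=\sup|u|+\ep^\alpha[u]_\alpha$. Let $\cX_\ep$ be the space of $w\in C^{2,\alpha}(N_\ep)$ with $w_s(\cdot,0)=0$ and $w(\cdot,\ep)=0$, with the norm $\ep^{-2}\sup|w|+\ep^{-1}\sup|Dw|+\|D^2w\|_\ep$. This norm controls $\|w_s/s\|_\ep$, because $w_s/s=\int_0^1w_{ss}(\theta,\sigma s)\,d\sigma$.

\begin{lemma}\label{lin}
Let $A(\theta)>0$ and $m(\theta)>0$ be of class $C^\alpha$. Then
$$Lw=\tr(A^{-1}\nt^2w)+m^{-1}(w_{ss}+bw_s/s)$$
is an isomorphism $\cX_\ep\to\cY_\ep$, and its inverse is bounded independently of $\ep\leq1$.
\end{lemma}

\begin{proof}
We first show, by Simon's scaling method \cite{Sim}, that
\begin{equation}\label{sch}
[D^2w]_\alpha\leq C[L_0w]_\alpha
\end{equation}
on the closed half-space, whenever $w_s(\cdot,0)=0$ and the left side is finite. If not, there are $w_j$ with $[D^2w_j]_\alpha=1$ and $[L_0w_j]_\alpha\to0$, such that $D^2w_j$ varies by at least $1/2$ between $P_j=(0,s_j)$ and a point at distance one from $P_j$.

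If $s_j$ is bounded, subtract the second order Taylor polynomial at the origin, which is even in $s$. A subsequence converges in $C^2_{\loc}$ to a solution of $L_0w=0$ with growth of order $2+\alpha$ and non-constant Hessian. This contradicts Lemma \ref{liou}.

If $s_j\to\infty$, observe that $|\partial_s\partial_\xi w_j|+|\partial_s^2w_j-\partial_sw_j/s|\leq Cs^\alpha$. So the gradient of $\partial_sw_j/s$ is $O(s^{\alpha-1})$. Subtracting the Taylor polynomial at $P_j$ and translating, we obtain in the limit an entire harmonic function with growth of order $2+\alpha$ and non-constant Hessian. This is again impossible, and \eqref{sch} follows.

Now dilate $N_\ep$ by $1/\ep$ and freeze coefficients. Use \eqref{sch} near $s=0$, with cut-off functions independent of $s$ for small $s$, and the classical Schauder estimates elsewhere. We get $\|w\|_{\cX_\ep}\leq C(\|Lw\|_\ep+\ep^{-2}\sup|w|)$. The barrier $\ep^2-s^2$ gives $\sup|w|\leq C\ep^2\sup|Lw|$.

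By the continuity method, it remains to prove surjectivity for $A=I$, $m=1$. If the right-hand side is a spherical harmonic times $s^j$, we must solve $u''+bu'/s-\kappa u=s^j$ with $\kappa\geq0$. There is an entire power series solution starting with $s^{j+2}$, and we adjust $u(\ep)$ with the positive even solution of the homogeneous equation. So the range contains all polynomials in $(\theta,s)$. Every element of $\cY_\ep$ is a uniform limit of polynomials that are bounded in $\cY_\ep$, and the estimate allows us to pass to the limit.
\end{proof}

\begin{lemma}\label{shell}
Let $h\in C^{2,\alpha}(\Sp)$ and $m\in C^\alpha(\Sp)$ be as in \eqref{M0}. There are $\delta_0,C>0$ with the following property. Suppose that $\ep^\alpha\leq\delta\leq\delta_0$, and that $\bar h\in C^{2,\alpha}(\Sp)$ and $\bar f\in\cY_\ep$ satisfy
$$\|\bar h-h\|_\ep+\|\nt^2(\bar h-h)\|_\ep\leq\delta,\qquad\|\bar f-\det M_0\|_\ep\leq\delta.$$
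Then there is $u\in C^{2,\alpha}(N_\ep)$, depending continuously on $\bar f$, such that
$$\det M[u]=\bar f,\qquad u_s(\cdot,0)=0,\qquad u(\cdot,\ep)=\bar h.$$
Moreover, $M[u]>0$, $\|u\|_{C^2}\leq C$, and $\|M[u]-M_0\|_\ep+\|u(\cdot,0)-h\|_{C^2}\leq C\delta$.
\end{lemma}

\begin{proof}
Let $m_\ep$ be a mollification of $m$ at scale $\ep$, so that $|m_\ep-m|+\ep^j|\nt^jm_\ep|\leq C\ep^\alpha$ for $j=1,2,3$. The function
$$u_0=\bar h+\frac{m_\ep\,(s^2-\ep^2)}{2(1+b)}$$
satisfies the boundary conditions, and $\|M[u_0]-M_0\|_\ep\leq C\delta$. Define $E:\cX_\ep\to\cY_\ep$ near zero by $E(w)=\log\det M[u_0+w]-\log\bar f$. Since $\cY_\ep$ is a Banach algebra,
$$\|E(0)\|_\ep\leq C\delta,\qquad\|DE(w)-L\|\leq C(\delta+\|w\|_{\cX_\ep}),$$
with $C$ independent of $\ep$. By Lemma \ref{lin}, $w\mapsto w-L^{-1}E(w)$ is a contraction of a ball of radius $C'\delta$ if $\delta_0$ is small. Take $u=u_0+w$, with $w$ the fixed point.
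\end{proof}

\begin{proof}[Proof of Theorem \ref{asym}]
The function $z$ is strictly convex. Its Monge-Amp\`ere measure is $f\,dx+|K|\delta_0$, where $K=\partial z(0)$ and $\delta_0$ is here the Dirac mass. If $|K|=0$, Caffarelli's theorems \cite{Caf2,Caf1} show that $Dz$, hence $f$, hence $D^2z$ are H\"older continuous across the origin. This is excluded, so $K$ has interior points.

Let $v(p)=\sup_{|x|\leq\rho}(p\cdot x-z(x))$. Then $v\geq0$ and $\{v=0\}=K$. On a small sublevel set of $v$,
$$\det D^2v=g\chi_{\{v>0\}},\qquad g(p)=1/\varphi(Dv,\,p\cdot Dv-v,\,p)\quad\text{outside }K.$$
By (A), $g$ has a positive H\"older extension to $K$, so (B) applies. By the monotonicity of $Dz$, if $x_j\to0$ and $x_j/|x_j|\to\theta$, then every limit of $Dz(x_j)$ maximizes $p\cdot\theta$ over $K$. Hence $\gamma(z)=\partial K$, and item (1) holds with $h\in C^{2,\beta}(\Sp)$.

Given $\theta$ and $r$, take orthonormal coordinates with $\theta=e_n$, and put
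$$\Phi_{\theta,r}(y)=(r^{1+n/2}y',ry_n),\qquad z_{\theta,r}=r^{-n-1}\big(z-Dh(\theta)\cdot x\big)\circ\Phi_{\theta,r},$$
$$Z_\theta(y)=\frac{y'\cdot A(\theta)y'}{2y_n}+\frac{m(\theta)}{n(n+1)}\,y_n^{n+1}.$$
Then $\det D^2z_{\theta,r}=f\circ\Phi_{\theta,r}$ and $D^2z_{\theta,r}(e_n)=M[\zeta](\theta,s)$.

\begin{claim}\label{blow}
On compact subsets of $\{y_n>0\}$, uniformly in $\theta$, the following hold as $r\to0$: $z_{\theta,r}$ is bounded in $W^{3,q}$ for every $q<\infty$, $z_{\theta,r}-Z_\theta\to0$ in $C^{2,\alpha}$ for every $\alpha<1$, and $|D(f\circ\Phi_{\theta,r})|\leq Cr$.
\end{claim}

\begin{proof}
It suffices to consider sequences with $r\to0$, along which $\theta$ and the coordinates converge. The Legendre transform of $z_{\theta,r}$ is
$$v_r(\xi)=r^{-n-1}v\big(Dh(\theta)+(r^{n/2}\xi',r^n\xi_n)\big).$$
Since $\partial K$ is $C^2$, the distance to $K$ of the argument of $v$ is $r^n(P_+(\xi)+o(1))$, locally uniformly, where $P(\xi)=\xi_n+\frac12\xi'\cdot A^{-1}\xi'$. By (B), a subsequence of $v_r$ converges to a convex function $v_\infty$ on $\R^n$ that is comparable to $P_+^{(n+1)/n}$. It solves $\det D^2v_\infty=\chi_{\{v_\infty>0\}}/\varphi(0,0,Dh(\theta))$.

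By (C), $v_\infty=\tilde P_+^{(n+1)/n}$ for some polynomial $\tilde P$ of degree two. As $\tilde P$ vanishes on $\{P=0\}$, it is a multiple of $P$. So the Legendre transform of $v_\infty$ is $y'\cdot Ay'/(2y_n)+cy_n^{n+1}$, and the equation forces $n(n+1)c=m$. By the continuity of the Legendre transform \cite[Theorems 11.34 and 7.17]{RW}, $z_{\theta,r}\to Z_\theta$ locally uniformly in $\{y_n>0\}$.

The limit is strictly convex, so $z_{\theta,r}$ has uniform local $C^{1,\alpha}$ bounds for some $\alpha$ \cite{Caf2}. We have
$$Dz\circ\Phi_{\theta,r}=Dh(\theta)+(r^{n/2}D'z_{\theta,r},\,r^n\partial_nz_{\theta,r}).$$
Hence $f\circ\Phi_{\theta,r}$ is uniformly H\"older continuous, and \cite{Caf1} gives uniform $C^{2,\alpha}$ bounds. The same formula now gives $|D(f\circ\Phi_{\theta,r})|\leq Cr$. The $W^{3,q}$ bounds follow by differentiating the equation, and the convergence follows by interpolation.
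\end{proof}

\begin{claim}\label{c2}
$\zeta\in C^2(N_\ep)$, with $\zeta=h$, $\zeta_s=0$ and $M[\zeta]=M_0$ at $s=0$. If $\alpha\leq\beta$ and $\bar h=\zeta(\cdot,\ep)$, then $\|\bar h-h\|_\ep+\|\nt^2(\bar h-h)\|_\ep\to0$ as $\ep\to0$.
\end{claim}

\begin{proof}
By Claim \ref{blow}, as $s\to0$ we have $\zeta\to h$, $Dz\to Dh$ and $M[\zeta]\to M_0$ uniformly. Also,
$$\tfrac n2rs\zeta_s=x\cdot Dz-z=\Big(\frac{m}{n+1}+o(1)\Big)r^{n+1},$$
so $\zeta_s/s\to m/(1+b)$. Thus all derivatives of $\zeta$ of order at most two extend continuously to $s=0$, with the stated values.

For the last assertion, it only remains to bound the H\"older quotient of $\nt^2\bar h$ between points at distance at most $\ep$. Let $r$ correspond to $s=\ep$, and put $\theta'=(r^{n/2}\xi,\sqrt{1-r^n|\xi|^2})$. Then
$$r^{-n}\big(\bar h(\theta')-Dh(\theta)\cdot\theta'\big)=z_{\theta,r}\big(\xi,\sqrt{1-r^n|\xi|^2}\big).$$
The right side converges in $C^{2,\alpha}_{\loc}$ to a quadratic polynomial in $\xi$. So that quotient is $o(\ep^{-\alpha})$.
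\end{proof}

Fix $0<\alpha<\alpha'=\min\{\beta,2/n\}$. By Claim \ref{c2}, $f=\varphi(J[\zeta])$ is of class $C^{\alpha'}$ on $N_\ep$ and equals $\det M_0$ at $s=0$. For small $\ep$ we can therefore apply Lemma \ref{shell}, with exponent $\alpha'$, to $\bar f=f$ and $\bar h=\zeta(\cdot,\ep)$. The resulting function $\tilde z=ru$ satisfies $D^2\tilde z>0$ and $\det D^2\tilde z=\det D^2z$ in a punctured ball. It agrees with $z$ at the center and on the boundary sphere. By the maximum principle, $\tilde z=z$. So $\zeta\in C^{2,\alpha'}(N_\ep)$, which proves item (2). We also get $\|M[\zeta]-M_0\|_\ep\to0$ as $\ep\to0$.

For item (3) we use the parameter trick of Angenent \cite{Ang}. Assume that $\varphi\in C^{k,1}_{\loc}$ with $k\geq1$, or that $\varphi$ is partially analytic. Let $\mathcal E[u]=\log\det M[u]-\log\varphi(J[u])$. The linearization of $\mathcal E$ at $\zeta$, as an operator $\cX_\ep\to\cY_\ep$ with exponent $\alpha$, differs from $L$ by an operator of norm $O(\|M[\zeta]-M_0\|_\ep+\ep)$. Fix $\ep$ so small that it is invertible.

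Let $\chi(s)$ be smooth, equal to $1$ near $0$ and to $0$ near $\ep$. For a skew-symmetric matrix $R$, put $\Theta_R(\theta,s)=(e^{\chi(s)R}\theta,s)$ and
$$\Psi(R,w)=\mathcal E\big[(\zeta+w)\circ\Theta_R^{-1}\big]\circ\Theta_R,\qquad w\in\cX_\ep.$$
By the chain rule, $M[u\circ\Theta_R^{-1}]\circ\Theta_R$ and $J[u\circ\Theta_R^{-1}]\circ\Theta_R$ are affine differential expressions in $u$, of orders two and one, whose coefficients are analytic in $R$. For $u=\zeta+w$ they depend analytically on $(R,w)$, with values in $C^\alpha$ and $C^{\alpha'}$ respectively.

Composition with a $C^{k,1}$ function is a $C^k$ map from $C^{\alpha'}$ to $C^\alpha$. Indeed, composition with each derivative of order at most $k$ is locally bounded in $C^{\alpha'}$ and continuous in the uniform norm. So $\Psi$ is $C^k$ near $(0,0)$. In the partially analytic case, the variable $|x|=r$ does not depend on $(R,w)$, and Cauchy's estimates show that $\Psi$ is analytic.

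Now $w_R=\zeta\circ\Theta_R-\zeta$ solves $\Psi(R,w_R)=0$. It is continuous in $R$ with values in $\cX_\ep$, because $\zeta\in C^{2,\alpha'}$. By the implicit function theorem, $R\mapsto w_R$ is $C^k$ (resp.\ analytic). Restricting to $s=0$, so is $R\mapsto h\circ e^R\in C^{2,\alpha}(\Sp)$. Hence $h$, and with it $\gamma(z)$, is $C^{k+2,\alpha}$ (resp.\ analytic).
\end{proof}

\section{Uniqueness in terms of the limit gradient}

\begin{theorem}\label{uniq}
Let $\varphi>0$ be locally Lipschitz and $z_1,z_2\in\cM_1$. If the support functions of $\gamma(z_1)$ and $\gamma(z_2)$ agree on a non-empty open set $O\subset\Sp$, then $z_1=z_2$ near the origin.
\end{theorem}

In this section $\nabla$, $\Hess$, $\Delta$, norms and integrals refer to a Hessian metric $G=D^2u$. The symbol $D$ still denotes Euclidean derivatives. The Christoffel symbols of $G$ are $\frac12u^{kl}u_{ijl}$, so
\begin{equation}\label{lap}
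\Delta F=u^{ij}F_{ij}-\tfrac12\langle\nabla\log\det G,\nabla F\rangle.
\end{equation}
The fourth derivatives of $u$ cancel in the curvature tensor, whose components are, up to sign, $\frac14u^{ac}(u_{ika}u_{jlc}-u_{ila}u_{jkc})$.

If $u\in W^{3,q}$, a smooth function need not have bounded Hessian for $G$. The next lemma provides functions that do.

\begin{lemma}\label{hess}
Let $B'\Subset B$ be balls and $q>2n$. Let $u_j$ be bounded in $W^{3,q}(B)$ and converge in $C^2(\overline B)$ to a smooth function $u$ with $D^2u>0$. Suppose that $D\log\det D^2u_j\to0$ uniformly. Then, for the metrics $G_j=D^2u_j$ with $j$ large:
\begin{enumerate}
\item There are functions $y_j^1,\dots,y_j^n\in W^{2,q}(B)$ that converge in $C^1$ to the coordinate functions and have bounded Hessians in $B'$.
\item If $F_j$ is bounded in $W^{2,q}(B)$ and $\Delta_jF_j$ is bounded in $W^{1,q}(B)$, then $\Hess_jF_j$ is bounded in $L^\infty(B')$. If moreover $F_j\to F$ in $C^1$ with $F$ smooth, then $\Hess_jF_j\to\Hess F$ uniformly in $B'$.
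\end{enumerate}
\end{lemma}

\begin{proof}
Solve $\Delta_jy_j^a=0$ in $B$ with boundary values $x^a$. By \eqref{lap}, $\Delta_jx^a\to0$ uniformly, so $y_j^a\to x^a$ in $W^{2,q}$. Thus the $y_j^a$ satisfy the hypotheses of (2), and it suffices to prove (2).

Drop the index $j$, and let $F,F'$ satisfy those hypotheses. Bochner's formula reads
\begin{multline*}
\Delta\langle\nabla F,\nabla F'\rangle=2\langle\Hess F,\Hess F'\rangle+2{\rm Ric}(\nabla F,\nabla F')\\
+\langle\nabla\Delta F,\nabla F'\rangle+\langle\nabla F,\nabla\Delta F'\rangle.
\end{multline*}
It holds weakly at our level of regularity. Indeed, multiply by a test function, and integrate by parts once on the left and once in each of the last two terms. Since ${\rm Ric}$ is quadratic in $D^3u$, all terms are then continuous under approximation of $u$ in $W^{3,q}$ and of $F,F'$ in $W^{2,q}$.

The right side is bounded in $L^{q/2}$, and $q/2>n$. The operator $\Delta$ is in divergence form with H\"older coefficients. So $\langle\nabla F,\nabla F'\rangle$ is bounded in $C^{1,\alpha}(B')$ for some $\alpha>0$ \cite[\S8.11]{GT}. Finally,
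\begin{multline*}
2\Hess F(\nabla y^a,\nabla y^c)=\langle\nabla y^a,\nabla\langle\nabla F,\nabla y^c\rangle\rangle+\langle\nabla y^c,\nabla\langle\nabla F,\nabla y^a\rangle\rangle\\
-\langle\nabla F,\nabla\langle\nabla y^a,\nabla y^c\rangle\rangle.
\end{multline*}
This bounds the Hessian. If $F_j\to F$ in $C^1$, the inner products converge uniformly, hence in $C^1(B')$, and the Hessians converge.
\end{proof}

The following proposition will be applied twice, first at the singularity and then at a regular point. The function $\sqrt T$ is the local length scale and $t$ is the weight.

\begin{proposition}\label{carl}
There is $\eta=\eta(n)>0$ with the following property. Let $\Omega\subset\R^n$ be open and bounded. Let $u,w\in W^{3,q}_{\loc}(\Omega)$ and $T,t\in W^{2,q}_{\loc}(\Omega)$ for all $q<\infty$, with $G=D^2u>0$ and $\det G$ between two positive constants. Assume that $0<T\leq1$, that $T\leq Ct$, and that for some $t_0>0$ the sets $\{t\leq t_0,\ T\geq\delta\}$, $\delta>0$, are compact. Assume also:
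\begin{enumerate}
\item[(H1)] $|\Delta T|\leq C$, and $X=T\nabla\log t$ and $\nu=X/|X|$ satisfy
$$\Big|\frac{|X|^2}{T}-2\lambda\Big|+\frac{|X-\nabla T|}{\sqrt T}+\big|\nabla X-\mu G-(\lambda-\mu)\nu\otimes\nu\big|\leq\eta,$$
where $(\lambda,\mu)$ is either $(\frac{n+1}2,\frac12)$ or $(2,0)$.
\item[(H2)] For each $x_0$ with $t(x_0)\leq t_0$ there is an affine map $\Phi:B_{\delta_0}\to\Omega$ such that $\Phi(0)=x_0$ and $\Phi^*G$ is comparable to $T(x_0)I$. The function $\hat w=w\circ\Phi/T(x_0)$ is bounded in $C^{2,1/2}$, and solves a homogeneous, uniformly elliptic linear equation with $C^{1/2}$ leading coefficients and bounded lower order ones. The radius $\delta_0$ and all bounds are independent of $x_0$.
\item[(H3)] $|w|\leq C_\ell T^\ell$ for every $\ell$, and
$|\Delta w|\leq C\big(|w|/T+|\nabla w|/\sqrt T+|D^2w|^2\big)$.
\end{enumerate}
Then $w=0$ on $\{t<t_1\}$ for some $t_1>0$.
\end{proposition}

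\begin{proof}
We first prove that, for large $\tau$ and $U\in W^{2,q}$ ($q>n$) with compact support in $\Omega$,
\begin{equation}\label{carleman}
\int t^{-2\tau}\big(\tau^3U^2/T+\tau|\nabla U|^2\big)\leq C\int t^{-2\tau}T(\Delta U)^2.
\end{equation}
Put $F=t^{-\tau}U$ and $Q=|X|^2/T^2$. Then $t^{-\tau}\Delta U=I_1+I_2+\tau(\Delta\log t)F$, where
$$I_1=\Delta F+\tau^2QF,\qquad I_2=\frac{2\tau}T\langle X,\nabla F\rangle,\qquad|\Delta\log t|\leq\frac CT.$$
Integration by parts gives
$$\int TI_1I_2=2\tau\int\Big(\tfrac12\dv X\,|\nabla F|^2-\nabla X(\nabla F,\nabla F)-\tfrac12\tau^2\dv(QX)F^2\Big).$$
By (H1), $\dv X=\lambda+(n-1)\mu+O(\eta)$, and
$$\langle X,\nabla Q\rangle=\frac{2\nabla X(X,X)}{T^2}-\frac{2|X|^2\langle X,\nabla T\rangle}{T^3}=(-2\lambda+O(\eta))Q.$$
So $\dv(QX)=-(\lambda-(n-1)\mu+O(\eta))Q$. For both choices of $(\lambda,\mu)$ we have $\lambda+(n-3)\mu\geq1$ and $\lambda-(n-1)\mu\geq1$. Writing $F_\nu=\langle\nu,\nabla F\rangle$, we obtain for small $\eta$
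$$2\int TI_1I_2\geq\int\big(\tau|\nabla F|^2+\tau^3QF^2-4\lambda\tau F_\nu^2\big),\qquad\int TI_2^2\geq4\lambda\tau^2\int F_\nu^2.$$
Since $Q\geq1/T$, it follows that $\int T(I_1+I_2)^2\geq\int(\tau|\nabla F|^2+\tau^3F^2/T)$ for $\tau\geq1$. The term $\tau(\Delta\log t)F$ contributes at most $C\tau^2\int F^2/T$, and is absorbed for large $\tau$. This proves \eqref{carleman}.

Next we record two local estimates. Let $t(x_0)\leq t_0$ and $E_\delta=\Phi(B_\delta)$, with $\delta\leq\delta_0$ and $\delta_0$ small. By (H1), $\log t$ and $\log T$ oscillate by at most $C\delta$ on $E_\delta$. The volume of $E_\delta$ is comparable to $\delta^nT(x_0)^{n/2}$. We claim that
\begin{equation}\label{local}
w(x_0)^2\leq\frac{C}{\delta^nT(x_0)^{n/2}}\int_{E_\delta}w^2,\qquad
|D^2w(x_0)|\leq\frac C{\delta^3}\Big(\frac{\sup_{E_\delta}|w|}{T(x_0)}\Big)^{3/4}.
\end{equation}
The first inequality is the local maximum principle \cite[Theorem 9.20]{GT} for $\hat w$. For the second, let $\omega=\sup_{B_\delta}|\hat w|\leq C$. The interior $W^{2,6n}$ estimate and the $C^{2,1/2}$ bound give
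$$|D^2\hat w(0)|\leq C(\delta')^{-1/6}\delta^{-2}\omega+C(\delta')^{1/2}\qquad\text{for }0<\delta'\leq\delta/2.$$
Choose $\delta'=c\,\delta\omega^{3/2}$ with $c$ small. This proves \eqref{local}. By (H3) and interior estimates, $|\nabla w|$ and $|D^2w|$ are also $O(T^\ell)$ on $\{t\leq t_0\}$, for every $\ell$.

Now put $a=1+n/2$, $a'=(3a-2)/2$, and
$$N(\sigma)=\sup_\Omega t^{-\sigma}T^{-a}|w|.$$
This is finite for every $\sigma>0$, by (H3) and $T\leq Ct$. Let $\sigma$ be large and $\tau=3\sigma/2$. Take a smooth function $\chi(t)$ equal to $1$ for $t\leq t_0/2$ and to $0$ for $t\geq t_0$, and set $U=T^{-a'}\chi(t)w$. Estimate \eqref{carleman} applies to $U$: cut off where $T$ is small, and use the infinite order vanishing to pass to the limit. By (H1) and (H3),
$$|\Delta U|\leq C\big(|U|/T+|\nabla U|/\sqrt T+\chi T^{-a'}|D^2w|^2\big)+C\,\mathbf 1_{\{t_0/2\leq t\leq t_0\}}.$$
The first two terms are absorbed by the left side of \eqref{carleman}. Since $2a'+1=2a+n/2$, we get
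$$\int_{\{t\leq t_0/2\}}t^{-3\sigma}T^{-2a-n/2}w^2\leq C\int_{\{t\leq t_0\}}t^{-3\sigma}T^{3-3a}|D^2w|^4+C^\sigma.$$

We apply \eqref{local} with $\delta=1/\sigma$, so that $t^\sigma$ varies by a bounded factor on $E_\delta$. The second inequality bounds the last integrand by $C\sigma^{12}N(\sigma)^3$. The first then bounds $t^{-3\sigma}T^{-2a}w^2$ on $\{t\leq t_0/4\}$. Elsewhere this quantity is at most $C^\sigma$. Therefore
$$N(3\sigma/2)^2\leq C\sigma^{n+12}\big(N(\sigma)^3+C^\sigma\big).$$
Let $\Lambda(\sigma)=\sigma^{-1}\log\max\{N(\sigma),C^\sigma\}$, with $C\geq1$. Then
$$\Lambda(3\sigma/2)\leq\Lambda(\sigma)+C'\sigma^{-1}\log\sigma.$$
These increments are summable along $\sigma_j=(3/2)^j\sigma_0$, so $\Lambda(\sigma_j)\leq\Lambda_0$ for all $j$. Hence $|w|\leq(e^{\Lambda_0}t)^{\sigma_j}$ for all $j$, and $w=0$ where $t<e^{-\Lambda_0}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{uniq}]
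Let $w=z_2-z_1$, $G=D^2z_1$ and $f=\det G$. Write $z_i=r\zeta_i$ and $W=\zeta_2-\zeta_1$. Choose $\psi(\theta)=\theta\cdot\theta_0-c_0$, with $0<c_0<1$, so that the cap $\{\psi\geq0\}$ lies in $O$.

\begin{claim}\label{flat}
For every $\ell$ we have $|W|\leq C_\ell(s/\psi^2)^\ell$ on $\{\psi>0\}\times[0,\ep]$.
\end{claim}

\begin{proof}
By Claim \ref{c2}, $|W|\leq Cs^2$ over the cap. Subtracting the logarithms of equations \eqref{polar},
\begin{equation}\label{Weq}
\tr(\mathcal A\,M[W])=O(|W|+|\nt W|+s|W_s|),\quad\mathcal A=\int_0^1M[\zeta_1+\kappa W]^{-1}d\kappa.
\end{equation}
The matrix $\mathcal A$ is continuous on $N_\ep$ and equals $M_0^{-1}$ on $O\times\{0\}$.

Put $\sigma=s/\psi^2$, and suppose that the claim fails for some $\ell>2$. For $\delta>0$, the quotient $|W|/(\delta\sigma+\sigma^\ell)$ is at most $Cs\psi^2/\delta$. So it attains its maximum at a point $(\theta_\delta,s_\delta)$ with $s_\delta>0$ and $\psi(\theta_\delta)>0$. This maximum tends to infinity as $\delta\to0$. Hence $\sigma(\theta_\delta,s_\delta)\to0$, and so $s_\delta/\psi(\theta_\delta)\to0$. It follows that
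$$W_\delta(\xi,s)=W\big(\exp_{\theta_\delta}(s_\delta\xi),s_\delta s\big)/W(\theta_\delta,s_\delta)$$
satisfies $|W_\delta|\leq(1+o(1))\max\{s,s^\ell\}$ on compact subsets of $\{s>0\}$.

By \eqref{Weq} and interior $W^{2,q}$ estimates, a subsequence converges locally in $C^1$. After a linear change of $\xi$, the limit satisfies
$$L_0W_0=0,\qquad|W_0|\leq\max\{s,s^\ell\},\qquad W_0(0,1)=1.$$
By Lemma \ref{liou}, $W_0$ is a polynomial. Being bounded in $\xi$, it depends only on $s$, so the equation forces it to be constant. This contradicts the last two conditions.
\end{proof}

Increasing $c_0$ slightly, we may assume from now on that $w=O(r^\ell)$ over $\{\psi>0\}$ for every $\ell$.

\begin{claim}\label{openset}
$w$ vanishes on a non-empty open subset of the punctured ball.
\end{claim}

\begin{proof}
Let $V=x\cdot Dz_1-z_1$. Then
$$\nabla V=x,\qquad(\Hess V)_{ij}=G_{ij}+\tfrac12x^k\partial_kG_{ij},\qquad\Delta V=n+\tfrac12x\cdot D\log f.$$
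We use the charts $\Phi_{\theta,r}$ on a fixed ball about $e_n$. By Claim \ref{blow}, $r^{-n-1}\Phi_{\theta,r}^*G$ approaches $G_0=D^2Z_\theta$, and $r^{-n-1}V\circ\Phi_{\theta,r}$ approaches $V_0=my_n^{n+1}/(n+1)$. In particular, $V$ is comparable to $r^{n+1}$, $|\nabla V|^2\leq CV$ and $|\Delta V-n|\leq Cr$. The two summands of $Z_\theta$ are homogeneous of degrees $1$ and $n+1$. So the formulas above give, for the metric $G_0$,
\begin{equation}\label{model}
|\nabla V_0|^2=(n+1)V_0,\qquad\Hess V_0=\tfrac12G_0+\tfrac n2\,\frac{dV_0\otimes dV_0}{|\nabla V_0|^2}.
\end{equation}

The function $V$ need not have bounded Hessian, so we correct it. Suppose that $|\Delta F-c|\leq CV^{\kappa-1}$ for constants $c$ and $\kappa>0$. For large $\Lambda$ we have $(\Delta-\Lambda/V)V^\kappa\leq-V^{\kappa-1}$. Solving Dirichlet problems on annuli that exhaust the punctured ball, with $CV^\kappa$ as a barrier, we find $\omega$ such that
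\begin{equation}\label{corr}
\Delta(F+\omega)=c+\Lambda\omega/V,\qquad|\omega|\leq CV^\kappa.
\end{equation}
By interior estimates, $r^{-(n+1)\kappa}\omega\circ\Phi_{\theta,r}$ is bounded in $W^{2,q}$, and hence in $C^1$. So the right side of the equation in \eqref{corr} has Lipschitz bounds in the charts, and Lemma \ref{hess} can be used along any sequence with $r\to0$.

First take $F=V$, $c=n$, $\kappa=1+\frac1{n+1}$, and put $T=V+\omega$. Then $r^{-n-1}T\circ\Phi_{\theta,r}-V_0\to0$ in $C^1$. Lemma \ref{hess} and \eqref{model} give, as $r\to0$,
\begin{equation}\label{HT}
\frac TV\to1,\qquad\frac{|\nabla T|^2}T\to n+1,\qquad\Big|\Hess T-\tfrac12G-\tfrac n2\,\frac{dT\otimes dT}{|\nabla T|^2}\Big|\to0.
\end{equation}

Next take $F=\psi(x/|x|)$. The functions $r^{-n/2}(F\circ\Phi_{\theta,r}-\psi(\theta))$ are bounded in $C^2$, so \eqref{lap} gives $|\Delta F|\leq Cr^{n/2}/V$. Use \eqref{corr} with $c=0$ and $\kappa=\frac n{2(n+1)}$. By Lemma \ref{hess}, $\hat\psi=F+\omega$ satisfies
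\begin{equation}\label{Hpsi}
|\hat\psi-\psi|+\sqrt T\,|\nabla\hat\psi|+T|\Hess\hat\psi|\leq Cr^{n/2}.
\end{equation}

Define $t=T/\hat\psi^4$ and $\Omega=\{0<|x|<\rho:\hat\psi>0,\ t<2t_0\}$. On $\Omega$ we have $T\leq Ct$. The quantity $e=r^{n/2}/\hat\psi$ satisfies $e^3\leq CT/\hat\psi^3\leq Ct$, since $3n/2\geq n+1$. So $r$ and $e$ are small on $\Omega$ if $t_0$ is small. Then \eqref{Hpsi} shows that $\psi>0$ on $\Omega$, and $w=O(T^\ell)$ there for every $\ell$. The sets $\{t\leq t_0,\ T\geq\delta\}$ are compact in $\Omega$. Let us check the remaining hypotheses of Proposition \ref{carl}.

We have $X=\nabla T-4T\nabla\hat\psi/\hat\psi$. By \eqref{Hpsi}, $|X-\nabla T|\leq Ce\sqrt T$ and $|\nabla X-\Hess T|\leq Ce$. With \eqref{HT}, this gives (H1) for $(\lambda,\mu)=(\frac{n+1}2,\frac12)$ and small $t_0$.

For (H2) at $x_0=r\theta$, take $\Phi(y)=\Phi_{\theta,r}(e_n+y)$. The bounds on $\nabla\log t$ and $\nabla\log T$ show that $\Phi(B_{\delta_0})\subset\Omega$ for a fixed $\delta_0$. Since $\theta\in O$, the function $r^{-n-1}w\circ\Phi_{\theta,r}$ is the difference of the rescalings of $z_2$ and $z_1$. So (H2) follows from Claim \ref{blow} by subtracting their equations.

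Finally, $G+D^2w$ is comparable to $G$ on $\Omega$. Expanding $\log\det$ at $G$, we get
$$|G^{ij}w_{ij}|\leq C|D^2w|^2+C\big(|w|+|Dw|_{\R^n}\big).$$
By Claim \ref{blow}, $G\leq CI/r\leq CI/T$ and $|\nabla\log f|\leq C/\sqrt T$. Together with \eqref{lap}, this gives (H3).

By Proposition \ref{carl}, $w=0$ on $\{t<t_1\}$. This set contains $r\theta_0$ for all small $r$.
\end{proof}

\begin{claim}
$w$ vanishes on the whole punctured ball.
\end{claim}

\begin{proof}
Locally in the punctured ball, $z_1,z_2\in W^{3,q}$ for all $q$. So $w$ solves a linear elliptic equation with $C^{1/2}$ leading coefficients and bounded lower order ones. Let $\mathcal Z$ be the interior of $\{w=0\}$, and suppose that it has a boundary point $x_*$ in the punctured ball.

Apply Lemma \ref{hess}(1) to the quadratic rescalings of $z_1$ at $x_*$. We obtain $C^1$ coordinates $y$ near $x_*$ with bounded Hessians. By elliptic regularity they lie in $W^{2,q}_{\loc}$ for all $q$, since they are harmonic. Every smooth function of $y$ then has bounded Hessian.

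There is a small ball in these coordinates that lies in $\mathcal Z$ and has a boundary point $x_0\notin\mathcal Z$. Let $d$ be the signed $y$-distance to its boundary, positive outside, multiplied by a constant so that $|\nabla d|(x_0)=1$. Put
$$\psi_0=\delta^2-|y-y(x_0)|^2,\quad T=d^2,\quad t=T/\psi_0^4,\quad\Omega=\{d>0,\ \psi_0>0,\ t<2t_0\}.$$
On $\Omega$ we have $d/\psi_0=\sqrt t\,\psi_0$, and
$$X=2d\nabla d+O(d^2/\psi_0),\qquad\nabla X=2\nabla d\otimes\nabla d+O(d+d/\psi_0).$$
So (H1) holds with $(\lambda,\mu)=(2,0)$ if $\delta$ and $t_0$ are small. Hypothesis (H2) holds at $x\in\Omega$ with $\Phi(\xi)=x+d(x)\xi$, because $w$ and $Dw$ vanish on $\{d=0\}$. The differential inequality in (H3) follows as before.

It remains to check that $w=O(d^\ell)$ for every $\ell$. For points $x\in\{d=0\}$ near $x_0$ and radii $\varrho\leq\varrho_\ell$, we have
$$\sup_{B_{\varrho/2}(x)}|w|\leq2^{-\ell}\sup_{B_\varrho(x)}|w|.$$
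Otherwise a blow-up would give a non-zero solution of an elliptic equation with constant coefficients in the unit ball, vanishing on a half ball. Iteration yields $w=O(d^\ell)$.

Proposition \ref{carl} now shows that $w=0$ near $x_0$, which is a contradiction. So $\mathcal Z$ is open and closed in the punctured ball, and it is non-empty by Claim \ref{openset}.
\end{proof}

This completes the proof of Theorem \ref{uniq}.
\end{proof}

\section{Existence of singular solutions and the proof of Theorem \ref{main}}

\begin{theorem}\label{exist}
Let $\varphi>0$ be locally Lipschitz and $\gamma\in\cM_2$.
\begin{enumerate}
\item Every neighborhood of $\gamma$ in $\cM_2$ contains $\gamma(z)$ for some $z\in\cM_1$.
\item If $\varphi$ is partially analytic and $\gamma$ is analytic, then $\gamma=\gamma(z)$ for some $z\in\cM_1$.
\end{enumerate}
\end{theorem}

\begin{proof}
Let $h$ be the support function of $\gamma$. For item (1) we may assume that $h$ is smooth. Fix $\alpha<2/n$ and a small $\delta>0$. Let $\mathcal B$ be the closed ball of radius $\delta$ about $\det M_0$ in $\cY_\ep$. For $\bar f\in\mathcal B$, let $u_{\bar f}$ be given by Lemma \ref{shell} with $\bar h=h$.

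We have $\|u_{\bar f}\|_{C^2}\leq C$, $u_{\bar f}(\cdot,\ep)=h$ and $\partial_su_{\bar f}(\cdot,0)=0$. So $J[u_{\bar f}]$ is uniformly bounded in $C^{0,2/n}$, and lies within $C\ep^{2/n}$ of $(0,0,Dh)$. Hence, for small $\ep$, the map $\bar f\mapsto\varphi(J[u_{\bar f}])$ sends $\mathcal B$ continuously into a compact subset of $\mathcal B$. By Schauder's theorem it has a fixed point. The corresponding $u$ solves \eqref{polar} with $M[u]>0$. Thus $z=ru$ belongs to $\cM_1$, and the support function $u(\cdot,0)$ of $\gamma(z)$ is within $C\delta$ of $h$ in $C^2$.

For item (2) we regard $\zeta=z/r$ as a function of $(\theta,r)$. Put $B=\nt^2\zeta+(\zeta+r\zeta_r)I$. Then
$$rD^2z=\begin{pmatrix}B&r\nt\zeta_r\\r(\nt\zeta_r)^T&r^2\zeta_{rr}+2r\zeta_r\end{pmatrix}.$$
When $B>0$, equation \eqref{ma} is therefore equivalent to
\begin{equation}\label{ck}
\zeta_{rr}+\frac2r\zeta_r=\frac{r^{n-2}\hat\varphi\big(r,r\theta,r\zeta,\nt\zeta+(\zeta+r\zeta_r)\theta\big)}{\det B}+B^{-1}\nt\zeta_r\cdot\nt\zeta_r,
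\end{equation}
and it implies $D^2z>0$. Write $\zeta=h+u$, and call the right side $F[u]$. Define $u_0=0$ and
$$\partial_ru_{j+1}(\theta,r)=\int_0^r(\sigma/r)^2F[u_j](\theta,\sigma)\,d\sigma,\qquad u_{j+1}(\theta,0)=0.$$

In analytic coordinates centered at a point of $\Sp$, $F$ is continuous in $r\geq0$. It is holomorphic and uniformly bounded near the origin in the variables $(\theta,u,u_r,\partial_\theta u,\partial_\theta u_r,\partial_\theta^2u)$. So it has a convergent majorant $F^\sharp$ in these variables that does not depend on $r$. Let $U_0=0$ and $\partial_r^2U_{j+1}=F^\sharp[U_j]$, with zero Cauchy data. The Taylor coefficients of $U_j$ are non-negative and increase with $j$. They are bounded by those of the Cauchy-Kowalevsky solution of $U_{rr}=F^\sharp[U]$ with zero data.

Since $(\sigma/r)^2\leq1$, induction shows the following for each small $r\geq0$: as power series in $\theta$, the difference $u_{j+1}-u_j$ and its $r$-derivative are majorized by $U_{j+1}-U_j$ and its $r$-derivative. So $u_j$ and $\partial_ru_j$ converge uniformly for small $r$ and small complex $\theta$.

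The iteration does not depend on the coordinates. By compactness of $\Sp$, we obtain a solution of \eqref{ck} on $\Sp\times(0,r_0]$ that is $C^2$, with $\zeta\to h$ in $C^2(\Sp)$ and $\zeta_r\to0$ as $r\to0$. Then $B>0$ for small $r$, and $Dz\to Dh(\theta)$. So $z=r\zeta\in\cM_1$ and $\gamma(z)=\gamma$.
\end{proof}

\subsection*{The proof of Theorem \ref{main}}

The map takes values in $\cM_2$ by Theorem \ref{asym}. If two ovaloids share an open piece, they have the same outer normals along it, since their curvatures are positive. So their support functions agree on an open set, and item (1) follows from Theorem \ref{uniq}. Item (2) is Theorem \ref{exist}(1). Item (3) follows from item (1), Theorem \ref{asym}(3) and Theorem \ref{exist}(2). The last assertion is proved by the first example below. \qed

\begin{remark}\label{examples}
Two examples show the limits of Theorem \ref{main}.
\begin{enumerate}
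\item Let $0<\alpha<1$ and $\varphi(x,z,p)=1+\big||p|^n-|x|^n-1\big|^\alpha$. The radial function $z=\int_0^{|x|}Y(\sigma^n)^{1/n}d\sigma$ satisfies $\det D^2z=Y'(|x|^n)$. So it solves \eqref{ma} if $Y'(t)=1+|Y(t)-t-1|^\alpha$. Both
$$Y(t)=1+t\qquad\text{and}\qquad Y(t)=1+t+\big((1-\alpha)t\big)^{1/(1-\alpha)}$$
do so. They give different germs, smooth away from the origin and with $D^2z>0$, whose limit gradient is the unit sphere.
\item Every smooth ovaloid is a limit gradient for \emph{some} smooth $\varphi$. Indeed, $z=rh(\theta)+r^{n+1}$ solves \eqref{ma} for the function defined near the ovaloid by
$$\varphi\big(Dh(\theta)+t\theta\big)=n(n+1)\det\big(A(\theta)+tI\big).$$
For a \emph{fixed} Lipschitz $\varphi$, in contrast, a non-trivial perturbation of a limit gradient that leaves an open piece unchanged is never a limit gradient. So ``analytic'' cannot be replaced by ``smooth'' in item (3) of Theorem \ref{main}.
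\end{enumerate}
\end{remark}

\section*{Appendix: Conical points of prescribed curvature in $\R^{n+1}$}

Let $\mathcal K>0$ be a function defined near $p_0\in\R^{n+1}$. Consider the germs at $p_0$ of boundaries $\Sigma$ of convex bodies such that $\Sigma$ is not $C^1$ at $p_0$, while $\Sigma\setminus\{p_0\}$ is $C^2$ and has Gauss-Kronecker curvature $\mathcal K$. The \emph{limit normal} of $\Sigma$ is the set of limit points at $p_0$ of its inner unit normal. A \emph{spherical ovaloid} is a subset of an open hemisphere of $\Sp^n$ whose central projection is an ovaloid. The next result extends the uniqueness statement in the Appendix of \cite{GJM}, where $n=2$ and $\mathcal K$ is analytic.

\begin{theorem}
If $\mathcal K$ is locally Lipschitz, then the limit normal of $\Sigma$ is a spherical ovaloid, and any non-empty open piece of it determines $\Sigma$ near $p_0$. The limit normals are $C^2$-dense among spherical ovaloids.
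\end{theorem}

\begin{proof}
Place $p_0$ at the origin, and take as vertical any direction interior to the tangent cone of the convex body. Then $\Sigma$ is locally the graph of a solution of \eqref{ma} with $\varphi=\mathcal K(x,z)(1+|p|^2)^{(n+2)/2}$, and $\cH=\R^n$. Up to sign, its limit gradient is the central projection of the limit normal. So the first and last assertions follow from Theorem \ref{main}.

Suppose that two limit normals share an open piece. By duality, the two tangent cones share an open piece of boundary and lie on the same side of it. So their interiors meet, and both hypersurfaces are graphs for the same vertical direction. Theorem \ref{main}(1) now applies.
\end{proof}

\end{document}
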